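\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{amsmath}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }
{\end{trivlist}}
\newenvironment{rmks}{\begin{trivlist}\item[]{\bf Remarks:} }
{\end{trivlist}}
\newenvironment{ex}{\begin{trivlist}\item[]{\bf Example:} }
{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }
{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}

\def\supp{\mathop{\rm supp}\nolimits}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}

\begin{document}
\title{Deformations and symplectic embeddings for three-dimensional Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We first show that two Anosov flows on a closed 3-manifold are joined by a path of Anosov flows if and only if they are orbit equivalent by a homeomorphism isotopic to the identity. This answers a question of R.~Potrie. The method is to place both flows on a smooth 3-manifold close to the graph of the equivalence and to interpolate linearly between their transverse differential forms. In the second part we apply the same interpolation to contact forms and solve the Hamiltonian embedding problem for the unit cotangent disc bundles of negatively curved Riemannian or Finsler metrics on a closed oriented surface: one can be moved into the interior of another precisely when its closed geodesics are uniformly shorter.
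\end{abstract}

\centerline{MSC classification: 37D20 53D35 53C60}

\section{Introduction}
There are two natural senses in which a pair of Anosov flows on a closed 3-manifold can be regarded as the same. They may be joined by a path of Anosov flows, or there may be an orbit equivalence isotopic to the identity, a homeomorphism taking the oriented orbits of one to those of the other. Structural stability says that the first relation implies the second. The converse is a question posed in Potrie's survey \cite{Pot}. The difficulty is that an orbit equivalence is usually nowhere near being differentiable across the orbits, whereas the Anosov condition concerns derivatives.

For Anosov diffeomorphisms of the 2-torus the corresponding problem was solved by Farrell and Gogolev \cite{FG} using Gibbs measures. For flows the strongest result we know is that of Bowden and Massoni \cite{BoM}. They approximate the equivalence by a diffeomorphism which almost preserves the weak foliations and, under orientability assumptions, obtain a path in the larger class of projectively Anosov flows. In the first part of this paper we prove that the converse holds (Theorem \ref{path}). No assumption of transitivity or orientability is needed.

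Our method has a parallel in Hitchin's paper \cite{Hit}. There a negatively curved surface is replaced by the action of its fundamental group on the space of geodesics, and this action is recorded by a closed decomposable 2-form on an auxiliary manifold. In its last section two such forms are placed on one manifold, and new geometry is obtained from their linear combinations. We combine forms that come from two {\it different} flows, on manifolds $M_0$ and $M_1$. Both sets of forms live on $M_0\times M_1$, and the graph of the equivalence is a topological 3-manifold in this product. In Section \ref{graph} we replace the graph by a smooth submanifold, treating the two factors symmetrically. Bowden and Massoni's approximation is the precedent for this step. What is new is an estimate which holds relative to both factors at once, and it allows us in Section \ref{deform} to take as our path a straight line in the space of one-forms.

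The second part brings in the lengths of closed orbits. Thurston \cite{Th} proved that for two hyperbolic metrics on a closed surface $\Sigma$ the supremum of the ratios $\ell_0(\gamma)/\ell_1(\gamma)$ of lengths of closed geodesics equals the best Lipschitz constant of a map between them. Guillarmou, Knieper and Lefeuvre \cite{GKL} raised the same question in variable curvature, but Gogolev and Marshall Reber \cite{GR} showed that one can lengthen every closed geodesic without there being a contracting diffeomorphism. Now a contraction is a diffeomorphism whose lift to $T^*\Sigma$ takes one unit disc bundle into the other. We show that Thurston's theorem survives if these lifts are replaced by arbitrary Hamiltonian diffeomorphisms $\varphi$. For the disc bundles $D_0,D_1$ of two negatively curved Riemannian or Finsler metrics, Theorem \ref{embed} and Proposition \ref{obstruct} give
$$\inf\{b>0:\varphi(D_0)\subset bD_1\ \mbox{for some}\ \varphi\}=\sup_\gamma\frac{\ell_0(\gamma)}{\ell_1(\gamma)}.$$

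That lengths obstruct embeddings is well known, and Stojisavljevi\'c and Zhang \cite{SZ} used this to bound the symplectic Banach--Mazur distance of Ostrover and Polterovich from below. Our result is that there is no other obstruction. In particular the inequalities between length spectrum and area due to Croke and Dairbekov \cite{CD}, and recently to Cossarini and Sabourau \cite{CS} for reversible Finsler metrics, come from actual inclusions when both geodesic flows are Anosov. The embedding is deduced from a statement about all three-dimensional Anosov Reeb flows, proved in Section \ref{contact}.

\section{Anosov flows}
\subsection{Transverse forms}
All our 3-manifolds are closed and connected, and vector fields are $C^\infty$ unless we say otherwise. A nowhere vanishing vector field $X$ on $M$, with flow $\phi_t$, is {\it Anosov} if there is a continuous invariant splitting $TM=\R X\oplus E^s\oplus E^u$ with $E^s$ exponentially contracted and $E^u$ exponentially expanded. We refer to \cite{FH} for the standard theory: the $C^1$-openness of this condition, structural stability and the closing lemma.

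The weak stable and weak unstable distributions $\R X\oplus E^s$ and $\R X\oplus E^u$ are integrable, and in three dimensions they are of class $C^1$ \cite{Has}. They are therefore the kernels of $C^1$ one-forms $u$ and $s$ respectively, each defined up to sign. Replace $u^2$ by $\int_0^T\phi_t^*u^2\,dt$. The Lie derivative of this is $\phi_T^*u^2-u^2$, a positive multiple of $u^2$ when $T$ is large. Treating $s$ in the same way and using integrability we obtain
\begin{equation}
du=\xi\wedge u,\qquad ds=-\zeta\wedge s,\qquad \xi(X)>0,\quad \zeta(X)>0
\label{structure}
\end{equation}
for continuous one-forms $\xi,\zeta$ on $M$.

\begin{ex}
The unit tangent bundle of a hyperbolic surface has a coframe with $d\omega=\eta\wedge\theta$, $d\theta=\omega\wedge\eta$, $d\eta=\omega\wedge\theta$, and the geodesic flow is dual to $\omega$. We can take $u=\theta+\eta$, $s=\theta-\eta$ and $\xi=\zeta=\omega$. The product $u\wedge s$ is twice $d\omega$, the pull-back of the symplectic form on the space of geodesics.
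\end{ex}

Conversely the Anosov property can be recognized from forms which satisfy (\ref{structure}) only approximately. This is the classical quadratic form criterion (see \cite{Wo}).

\begin{prp}\label{criterion}
Let $X$ be a nowhere vanishing $C^1$ vector field on $M$ and $u,s$ pointwise independent $C^1$ one-forms, defined up to sign, which vanish on $X$. If
$$u(v)\,du(X,v)-s(v)\,ds(X,v)>0$$
for all tangent vectors $v\notin\R X$, then $X$ is Anosov.
\end{prp}
\begin{prf}
The expression is half the derivative along the flow of the quadratic form $q=u^2-s^2$ on $TM/\R X$. By compactness $\dot q\ge c(u^2+s^2)\ge c\vert q\vert$ for some $c>0$. So the flow takes the cone $q\ge 0$ into its interior and expands its vectors exponentially, and the reversed flow does the same for $q\le 0$. Intersecting the nested images of these cones splits $TM/\R X$ into an expanded and a contracted line bundle.

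Choose a one-form $\tau$ with $\tau(X)=1$. Then $\tau(D\phi_1v)-\tau(v)$ depends only on the class of $v$ in $TM/\R X$. If this class is contracted, $\tau(D\phi_nv)$ therefore converges exponentially fast, and the vectors for which the limit is zero form $E^s$. The construction of $E^u$ is the same.
\end{prf}

The hypothesis is unchanged when $X$ is multiplied by a positive function.

\subsection{Orbit equivalences}
Let $X_0,X_1$ be Anosov vector fields on $M_0,M_1$ and let $h:M_0\rightarrow M_1$ be an orbit equivalence. It takes weak stable and weak unstable leaves to leaves of the same kind, and
$$h(\phi^0_tm)=\phi^1_{c(m,t)}h(m)$$
for a continuous cocycle $c$ which is strictly increasing in $t$. If $g$ is a continuous function such that $c(m,t)+g(\phi^0_tm)$ is still strictly increasing, then $m\mapsto\phi^1_{g(m)}h(m)$ is another orbit equivalence. We say that it is obtained by {\it sliding} $h$. Scaling $g$ to zero gives an isotopy between the two.

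We regard $X_0,X_1$ as vector fields on $M_0\times M_1$, and the forms $u_i,s_i,\xi_i,\zeta_i$ of (\ref{structure}) as forms on this product. Lengths of vectors are measured in a fixed product metric. Let $G$ be the graph of $h$, and write $\ell_i$ for the period of a closed orbit of $X_i$. The first step is to put $G$ inside a smooth hypersurface.

\begin{prp}\label{time}
After sliding $h$, there is a smooth function $R$ on a neighbourhood of $G$ which vanishes on $G$ and satisfies $X_0R<0<X_1R$. If the ratios $\ell_1(h\gamma)/\ell_0(\gamma)$ lie in a compact subset of an interval $(a,b)$, we can arrange that $f=-X_0R/X_1R$ takes values in $(a,b)$.
\end{prp}
\begin{prf}
Slide by $g(m)=T^{-1}\int_0^Tc(m,r)\,dr$. The cocycle property gives
$$c(m,t)+g(\phi_t^0m)=\frac{1}{T}\int_t^{t+T}c(m,r)\,dr,$$
whose derivative in $t$ is $c(\phi^0_tm,T)/T$. So we may assume that $h$ is differentiable along orbits, with a continuous positive speed $f^*$. Repeating the operation replaces $f^*$ by its average over orbit segments of length $T$.

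The mean of $f^*$ over a closed orbit $\gamma$ is $\ell_1(h\gamma)/\ell_0(\gamma)$. By the closing lemma every ergodic invariant measure is a weak limit of measures on closed orbits, so the means of $f^*$ for all invariant probability measures lie in $(a,b)$. A weak limit of orbit segments with $T\rightarrow\infty$ is such a measure. Taking $T$ large we may therefore assume that $a<f^*<b$.

Cover $G$ by finitely many products of smooth flow boxes such that $h$ maps the first factor into the second. If $t_1$ is the time coordinate on the second factor of the $j$th product, put
$$R_j(m_0,m_1)=t_1(m_1)-t_1(h(m_0)).$$
This continuous function vanishes on $G$ and has $X_1R_j=1$, $X_0R_j=-f^*$. For a smooth partition of unity $\rho_j$, the sum $\sum\rho_jR_j$ has the same value and the same two derivatives at points of $G$. Now smooth each term by convolution in flow box coordinates, where $X_0$ and $X_1$ are constant. We get a smooth function $R$ such that on $G$ the triple $(R,X_0R,X_1R)$ is as close as we wish to $(0,-f^*,1)$.

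There is then a unique small $g(m)$, continuous in $m$, with $R(m,\phi^1_{g(m)}h(m))=0$. By the implicit function theorem the map $m\mapsto \phi^1_{g(m)}h(m)$ has speed $-X_0R/X_1R$ along orbits. This is close to $f^*$, so we can slide by $g$ and the proposition follows.
\end{prf}

From now on $h$ and $R$ are fixed.

\section{The graph of an equivalence}\label{graph}
\subsection{Monotone curves}
Across the weak stable leaves, $h$ is a monotone function of one variable, and its graph is a curve in the $(x_0,x_1)$-plane. Following Minty \cite{Min} we turn the axes through $45^\circ$. The graph of a continuous strictly increasing function then becomes
$$x_1-x_0=w(x_0+x_1)$$
where
\begin{equation}
\vert w(z)-w(z')\vert<\vert z-z'\vert\quad\mbox{for } z\ne z'.
\label{strict}
\end{equation}
Horizontal and vertical tangents correspond to $w'=\mp1$. We can keep $w'$ a distance $\kappa$ from these values while moving the curve by much less than $\kappa$.

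\begin{prp}\label{curve}
Suppose $w$ satisfies (\ref{strict}) on a compact interval $I$. Then for $0<\kappa<1$ there are smooth functions $w^\kappa$ with $\vert (w^\kappa)'\vert\le 1-\kappa$ and $\sup_I\vert w^\kappa-w\vert=o(\kappa)$ as $\kappa\rightarrow 0$.
\end{prp}
\begin{prf}
The function
$$\tilde w(z)=\min_{z'\in I}\big(w(z')+(1-\kappa)\vert z-z'\vert\big)$$
on $\R$ has Lipschitz constant $1-\kappa$. If $z\in I$ and the minimum is attained at $z'$ then
$$(1-\kappa)\vert z-z'\vert\le w(z)-w(z')\le\vert z-z'\vert$$
and so $0\le w(z)-\tilde w(z)\le\kappa\vert z-z'\vert$. For each $r>0$, compactness and (\ref{strict}) show that the difference quotients of $w$ over intervals of length at least $r$ are bounded away from $\pm1$. Hence $\vert z-z'\vert<r$ once $\kappa$ is small enough, uniformly in $z$, and $w-\tilde w=o(\kappa)$. Finally convolve $\tilde w$ with a positive kernel of width $\kappa^2$.
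\end{prf}

\subsection{Smoothing}
The equivalence matches the local coorientations of the two weak stable foliations, and we always pair the signs of $u_0$ and $u_1$ accordingly. Near $G$ they then take values in a single flat line bundle with holonomy $\pm1$, and so do the functions $P_j$ below. We may therefore add and differentiate them as if they were ordinary forms and functions. The same applies to $s_0,s_1$.

\begin{thm}\label{smooth}
For each $\epsilon>0$ there is a diffeomorphism $\Phi:M_0\rightarrow M_1$, within distance $\epsilon$ of $h$, whose graph $N$ lies in the hypersurface $R=0$ and carries positive continuous functions $p_0,p_1,q_0,q_1$ such that
\begin{equation}
\begin{split}
\vert p_1u_1(v)-p_0u_0(v)\vert&\le\epsilon\min(p_0,p_1)\,\vert v\vert\\
\vert q_1s_1(v)-q_0s_0(v)\vert&\le\epsilon\min(q_0,q_1)\,\vert v\vert
\end{split}
\label{estimate}
\end{equation}
for all $v\in TN$.
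\end{thm}
\begin{prf}
We begin by describing $G$ by three continuous equations.

Locally the weak stable plaques in $M_i$ are the level sets of a $C^1$ function $x_i$ with $dx_i$ a positive multiple of $u_i$. Since $h$ and its inverse take plaques into plaques, $x_1\circ h$ is locally a continuous strictly increasing function of $x_0$. There are similar functions $y_i$ for the weak unstable plaques. Cover $G$ by finitely many open sets $B_j\times h(B_j)$, where $B_j$ is a small ball on whose closure this description holds. Take smooth functions $\rho_j\ge 0$ with compact support in these sets and with sum $1$ near $G$. On the $j$th set put
$$P_j=x_1-x_0-w_j(x_0+x_1)$$
where $w_j$ describes the monotone curve as above.

The sign of $P_j$ is that of $x_1(m_1)-x_1(h(m_0))$, and since $w_j$ is Lipschitz, $\vert P_j\vert$ is comparable to the distance from $(x_0,x_1)$ to the curve. Near a point of $G$ common to two of the sets, the two pairs $(x_0,x_1)$ are related by a product of increasing $C^1$ diffeomorphisms which takes one curve to the other. So near such a point $P_j$ and $P_k$ have the same sign, and each is bounded by a constant times the other. Put $P=\sum\rho_jP_j$. By compactness there are $C,r>0$ such that on the neighbourhood
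$$W=\{(m_0,m_1):d(m_1,h(m_0))\le r\}$$
of $G$ we have
\begin{equation}
\mbox{$P_j$ and $P$ have the same sign and }\vert P_j\vert\le C\vert P\vert\quad\mbox{on } W\cap\supp\rho_j.
\label{compare}
\end{equation}
Define $Q$ in the same way from $y_0,y_1$.

We take $r$ so small that $X_0R<0<X_1R$ on $W$, that each slice $W_m=W\cap(\{m\}\times M_1)$ is a ball lying in the support of some $\rho_j$, and that
$$(x_1-x_1(h(m)),\ y_1-y_1(h(m)),\ R)$$
is a coordinate system on this ball. The components of $(P,Q,R)$ have the same signs as these coordinates, so the linear homotopy between the two maps creates no new zeros. Thus on $W_m$ the map $(P,Q,R)$ vanishes only at the centre and has degree $\pm1$.

Now replace each $w_j$ by the function $w_j^\kappa$ of Proposition \ref{curve}. This gives $C^1$ functions $P_j^\kappa=P_j+o(\kappa)$ and $P^\kappa=\sum\rho_jP_j^\kappa=P+o(\kappa)$. We have
$$dP_j^\kappa=(1-(w_j^\kappa)')\,dx_1-(1+(w_j^\kappa)')\,dx_0$$
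and both coefficients are at least $\kappa$. Hence
\begin{equation}
dP^\kappa=p_1u_1-p_0u_0+\sum_jP_j^\kappa\,d\rho_j
\label{dP}
\end{equation}
where $p_0,p_1$ are continuous and bounded below by $c\kappa$, with $c>0$ independent of $\kappa$. Construct $Q^\kappa,q_0,q_1$ likewise. Choose smooth $\hat P,\hat Q$ within $\kappa^2$ of $P^\kappa,Q^\kappa$ in the $C^1$ norm, and let $N\subset W$ be the set where $\hat P=\hat Q=R=0$.

On $N$ we have $P=o(\kappa)$. By (\ref{compare}) each $P_j$, and therefore each $P_j^\kappa$, is $o(\kappa)$ on $N\cap\supp\rho_j$. So the last term in (\ref{dP}) is $o(\kappa)$, which is negligible compared with {\it both} $p_0$ and $p_1$. For small $\kappa$ it follows that at all points of $N$
\begin{equation}
\begin{split}
\vert d\hat P-(p_1u_1-p_0u_0)\vert&\le\epsilon\min(p_0,p_1)\\
\vert d\hat Q-(q_1s_1-q_0s_0)\vert&\le\epsilon\min(q_0,q_1).
\end{split}
\label{dhat}
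\end{equation}

It remains to show that $N$ is the graph of a diffeomorphism, and for this we may assume that $\epsilon$ is small. As $\kappa\rightarrow0$ the map $(\hat P,\hat Q,R)$ converges uniformly to $(P,Q,R)$. So $N$ is as close to $G$ as we wish, and the degree on each slice $W_m$ is still $\pm1$. By (\ref{dhat}) the Jacobian along the slice at any zero is
$$d\hat P\wedge d\hat Q\wedge dR=p_1q_1\big(u_1\wedge s_1\wedge dR+O(\epsilon)\big).$$
Since $X_1R>0$, the form $u_1\wedge s_1\wedge dR$ is uniformly nonzero on the slices. All the zeros in $W_m$ are thus nondegenerate and of the same sign, so there is exactly one. Hence $N$ is the graph of a smooth map $\Phi$ close to $h$.

The same calculation in the $M_0$ directions, using $X_0R<0$, shows that $\Phi$ is a local diffeomorphism. It is then a covering map homotopic to the homeomorphism $h$, and so is a diffeomorphism. Finally $d\hat P$ and $d\hat Q$ vanish on $TN$, and (\ref{dhat}) gives (\ref{estimate}).
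\end{prf}

\begin{rmk}
The ratio $p_0/p_1$ is roughly the derivative of $\Phi$ across the weak stable leaves, and we have no bound on it, above or below, as $\epsilon\rightarrow 0$. The minimum on the right hand side of (\ref{estimate}) makes such a bound unnecessary.
\end{rmk}

\section{Deformations}\label{deform}
\subsection{Linear interpolation}
Choose a smooth one-form $\tau$ on $M_0$ with $\tau(X_0)=1$. The five forms $\tau,u_0,s_0,u_1,s_1$ are a coframe for $\ker dR$ over $W$, and the vector field dual to $\tau$ is
$$V=X_0+fX_1$$
with $f$ as in Proposition \ref{time}. So for $v\in\ker dR$, and in particular for $v\in TN$,
\begin{equation}
\vert v-\tau(v)V\vert\le C\big(\vert u_0(v)\vert+\vert u_1(v)\vert+\vert s_0(v)\vert+\vert s_1(v)\vert\big).
\label{norm}
\end{equation}
Since $R$ and $W$ were chosen before $\epsilon$, this constant is independent of $\epsilon$. The same is true of all constants below, which are also independent of the parameter $t\in[0,1]$.

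\begin{prp}\label{line}
If $\epsilon$ is small enough, then for every $t\in[0,1]$ the forms
$$\tau,\qquad u=(1-t)u_0+tu_1,\qquad s=(1-t)s_0+ts_1$$
are a coframe on $N$. The vector field $Z_t$ dual to $\tau$ satisfies $Z_t=V+O(\epsilon)$ and is Anosov.
\end{prp}
\begin{prf}
Put $p=(1-t)p_1+tp_0$ and $e=(p_1u_1-p_0u_0)/p$. Since $p\ge\min(p_0,p_1)$, the estimate (\ref{estimate}) gives $\vert e(v)\vert\le\epsilon\vert v\vert$ on $TN$. Solving for $u_0$ and $u_1$,
\begin{equation}
u_0=\frac{p_1}{p}u-te,\qquad u_1=\frac{p_0}{p}u+(1-t)e,
\label{solve}
\end{equation}
and there are similar formulas for $s_0,s_1$. If $v\in TN$ and $u(v)=s(v)=0$, then (\ref{norm}) and (\ref{solve}) give $\vert v-\tau(v)V\vert\le4C\epsilon\vert v\vert$. For small $\epsilon$ this shows that $\tau,u,s$ have no common kernel, and that $Z_t=V+O(\epsilon)$. The vector field $Z_t$ is of class $C^1$ because the coframe is.

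From the structure equations (\ref{structure}) and (\ref{solve}) we find
\begin{equation}
du=\xi\wedge u+t(1-t)(\xi_1-\xi_0)\wedge e,\qquad \xi=\frac{(1-t)p_1\xi_0+tp_0\xi_1}{p}.
\label{du}
\end{equation}
The form $\xi$ is a convex combination of $\xi_0$ and $\xi_1$, and both $\xi_0(V)=\xi_0(X_0)$ and $\xi_1(V)=f\xi_1(X_1)$ are positive. So $\xi(Z_t)\ge c$ for a constant $c>0$ when $\epsilon$ is small.

To control the other term, take $v\in TN$ with $\tau(v)=0$. Since $t(1-t)(p_0+p_1)\le p$, equation (\ref{solve}) gives
$$t(1-t)\big(\vert u_0(v)\vert+\vert u_1(v)\vert\big)\le\vert u(v)\vert+\epsilon\, t(1-t)\vert v\vert.$$
Add the corresponding inequality for $s$ and use (\ref{norm}). If $4C\epsilon\le1$ the result is
$$t(1-t)\vert v\vert\le2C\big(\vert u(v)\vert+\vert s(v)\vert\big).$$
The second term of (\ref{du}) evaluated on $(Z_t,v)$ is $O(\epsilon)\,t(1-t)\vert v\vert$, and therefore
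$$du(Z_t,v)=\xi(Z_t)u(v)+O(\epsilon)\big(\vert u(v)\vert+\vert s(v)\vert\big).$$
In the same way
$$ds(Z_t,v)=-\zeta(Z_t)s(v)+O(\epsilon)\big(\vert u(v)\vert+\vert s(v)\vert\big)$$
where $\zeta$ is a convex combination of $\zeta_0,\zeta_1$ and we may assume $\zeta(Z_t)\ge c$. Hence
$$u(v)\,du(Z_t,v)-s(v)\,ds(Z_t,v)\ge(c-O(\epsilon))\big(u(v)^2+s(v)^2\big).$$
Neither side changes when a multiple of $Z_t$ is added to $v$, so for small $\epsilon$ Proposition \ref{criterion} applies.
\end{prf}

\subsection{Path components}
We can now answer the question in the introduction.

\begin{thm}\label{path}
\begin{enumerate}
\item
An orbit equivalence between Anosov vector fields $X_0,X_1$ on closed 3-manifolds is isotopic to a diffeomorphism $\Phi$ such that $X_0$ and $\Phi^*X_1$ are joined by a path of smooth Anosov vector fields.
\item
Two Anosov vector fields on the same closed 3-manifold are joined by such a path if and only if they are orbit equivalent by a homeomorphism isotopic to the identity.
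\end{enumerate}
\end{thm}
\begin{prf}
Sufficiently close homeomorphisms of a closed manifold are isotopic \cite{EK}, so for small $\epsilon$ the diffeomorphism $\Phi$ of Theorem \ref{smooth} is isotopic to $h$. Identify $N$ with $M_0$ by projection. Then $Z_0=X_0$, while $Z_1$ is annihilated by $u_1,s_1$ and close to $V$, so it is a positive smooth multiple of $\Phi^*X_1$. Follow the path $Z_t$ and then deform this multiple linearly to $1$. This is a path of Anosov vector fields, continuous in the $C^1$ topology, with smooth endpoints. The Anosov condition is $C^1$-open, so we can replace it by a nearby polygonal path with smooth vertices and the same endpoints. This proves the first part.

By the theorems of Cerf \cite{Ce} and Hatcher \cite{Hat}, a diffeomorphism of a closed 3-manifold which is isotopic to the identity through homeomorphisms is smoothly isotopic to it. If $h$ is isotopic to the identity we can therefore join $\Phi^*X_1$ to $X_1$ through pull-backs of $X_1$. Conversely, structural stability applied along a path gives an orbit equivalence which is a composition of homeomorphisms close to the identity.
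\end{prf}

\begin{rmks}

\noindent 1. Results known up to orbit equivalence now hold up to deformation. For example, by Asaoka's theorem \cite{As} every transitive Anosov flow in three dimensions can be deformed through Anosov flows to one which preserves a smooth volume. By Marty's \cite{Mar}, every skew $\R$-covered one can be deformed to a Reeb flow.

\noindent 2. We do not claim that the path stays within a smaller class, such as Reeb or geodesic flows, when its endpoints belong to that class.
\end{rmks}

\section{Contact forms}\label{contact}
Suppose now that $X_0,X_1$ are the Reeb vector fields of contact forms $\alpha_0,\alpha_1$. The decomposable forms $d\alpha_i$ are pulled back from the two orbit spaces, and for geodesic flows they give the symplectic structure studied in \cite{Hit}. It is known that orbit equivalent Anosov Reeb flows have isomorphic contact structures (see the appendix, with Bowden, to the paper \cite{BM} of Barthelm\'e and Mann). Interpolating on $N$ gives an isomorphism whose conformal factor is controlled by the periods.

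\begin{thm}\label{factor}
Let $h$ be an orbit equivalence between the Anosov Reeb flows of contact forms $\alpha_0,\alpha_1$ on closed 3-manifolds, and suppose that
$$0<a<\inf_\gamma\frac{\ell_1(h\gamma)}{\ell_0(\gamma)},\qquad \sup_\gamma\frac{\ell_1(h\gamma)}{\ell_0(\gamma)}<b.$$
Then $h$ is isotopic to a diffeomorphism $\Psi$ with $\Psi^*\alpha_1=F\alpha_0$ and $a<F<b$.
\end{thm}
\begin{prf}
By Proposition \ref{time} we can take $a<f<b$ on $W$. We have $\alpha_0(V)=1$ and $\alpha_1(V)=f$, and $Z_0,Z_1$ are both $V+O(\epsilon)$. So for small $\epsilon$
\begin{equation}
0<a\,\alpha_0(v)<\alpha_1(v)<b\,\alpha_0(v)
\label{cone}
\end{equation}
for $v=Z_0$ and $v=Z_1$, and hence for every nontrivial combination of these with nonnegative coefficients.

Restrict both contact forms to $N$ and orient it by $\Omega=\alpha_0\wedge d\alpha_0$. Both projections are diffeomorphisms and $Z_i$ projects to a multiple of $X_i$, so $d\alpha_i=J_i\,i_{Z_i}\Omega$ with $J_0=1$ and $J_1$ nowhere zero. Stokes's theorem gives
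$$\int_NJ_1\,\alpha_0(Z_1)\,\Omega=\int_N\alpha_0\wedge d\alpha_1=\int_N\alpha_1\wedge d\alpha_0=\int_N\alpha_1(Z_0)\,\Omega>0$$
and therefore $J_1>0$.

Put $\alpha_t=(1-t)\alpha_0+t\alpha_1$. Then $d\alpha_t=i_{Y_t}\Omega$ where $Y_t=(1-t)Z_0+tJ_1Z_1$, and this vector field satisfies (\ref{cone}). In particular $\alpha_t\wedge d\alpha_t=\alpha_t(Y_t)\Omega$ is positive, so $\alpha_t$ is a contact form with Reeb vector field $Y_t/\alpha_t(Y_t)$.

We now follow the proof of Gray's theorem. Let $\mu_t$ be the value of $\dot\alpha_t=\alpha_1-\alpha_0$ on the Reeb vector field. There is a unique vector field $A_t$ in $\ker\alpha_t$ with $i_{A_t}d\alpha_t=\mu_t\alpha_t-\dot\alpha_t$, and the isotopy $\psi_t$ which it generates satisfies
$$\frac{d}{dt}\psi_t^*\alpha_t=\psi_t^*(\mu_t\alpha_t).$$
Thus $\psi_1^*\alpha_1=F\alpha_0$ with $\log F=\int_0^1\mu_t\circ\psi_t\,dt$. Writing $\lambda=\alpha_1(Y_t)/\alpha_0(Y_t)$ we have
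$$\mu_t=\frac{\lambda-1}{1-t+t\lambda}.$$
This is strictly increasing in $\lambda$, and $a<\lambda<b$ by (\ref{cone}). For constant $\lambda$ its integral over $0\le t\le 1$ is $\log\lambda$, so $\log a<\log F<\log b$. Composing $\psi_1$ with the identifications $M_0\cong N\cong M_1$ gives $\Psi$.
\end{prf}

\section{Finsler surfaces}
\subsection{Disc bundles}
Let $\Sigma$ be a closed oriented surface of genus greater than one. A Finsler metric, which we take to be smooth and strongly convex but not necessarily reversible, is determined by its unit disc bundle $D\subset T^*\Sigma$. The canonical one-form $\omega$ restricts to a contact form on $U=\partial D$, and its Reeb flow is the geodesic flow. We call the metric {\it Anosov} if this flow is. Negative curvature is a sufficient condition \cite{Fo}. For nontrivial $\gamma\in\pi_1(\Sigma)$ let $\ell(\gamma)$ be the least length of an oriented loop in its free homotopy class. Replacing $D$ by $bD$ multiplies $\ell$ by $b$.

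\begin{ex}
Translating $D$ by a small closed one-form $\sigma$ gives a new Finsler metric, with lengths $\ell(\gamma)+\int_\gamma\sigma$. The translation is always symplectic, but it is Hamiltonian only when $\sigma$ is exact. This is why the Hamiltonian group is the one to compare with the marked length spectrum.
\end{ex}

We need two results from the literature. In both, $\pi_1(\Sigma)$ is identified with the quotient of $\pi_1(U)$ by its centre, and induced automorphisms are taken up to conjugation.
\begin{itemize}
\item
Any Anosov flow on $U$ is orbit equivalent to the geodesic flow of a given hyperbolic metric (Ghys \cite{Gh}). The equivalence can be chosen to induce the identity on $\pi_1(\Sigma)$, because every automorphism is induced by a self-equivalence of the latter flow (Gromov \cite{Gr}).
\item
Any coorientation-preserving contactomorphism of the manifold of rays in $T^*\Sigma$ is contact isotopic to the lift of a diffeomorphism of $\Sigma$ (Giroux and Massot \cite{GM}). If it induces the identity on $\pi_1(\Sigma)$, it is therefore contact isotopic to the identity.
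\end{itemize}
By the first of these, an Anosov metric has exactly one closed geodesic in each nontrivial free homotopy class. Its length is $\ell(\gamma)$, and $\ell(\gamma^k)=k\ell(\gamma)$ for $k>0$.

\subsection{The embedding}
\begin{thm}\label{embed}
Let $D_0,D_1$ be the unit disc bundles of two Anosov Finsler metrics on $\Sigma$, and suppose that
$$0<a<\inf_\gamma\frac{\ell_0(\gamma)}{\ell_1(\gamma)},\qquad\sup_\gamma\frac{\ell_0(\gamma)}{\ell_1(\gamma)}<b.$$
Then there is a compactly supported Hamiltonian diffeomorphism $\varphi$ of $T^*\Sigma$ with
$$aD_1\subset\varphi(D_0)\subset bD_1.$$
\end{thm}
\begin{prf}
There is an orbit equivalence $h:U_0\rightarrow U_1$ which induces the identity on $\pi_1(\Sigma)$, and it matches the closed geodesics in each free homotopy class. By Theorem \ref{factor} it is isotopic to a diffeomorphism $\Psi$ with $\Psi^*\omega=F\omega$ and $1/b<F<1/a$.

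Rescale in the fibres and consider the map $m\mapsto F(m)^{-1}\Psi(m)$ from $U_0$ to $T^*\Sigma$. It preserves $\omega$, and it extends to a diffeomorphism $\hat\Psi$ of the complement of the zero section which commutes with positive scalars and still preserves $\omega$. The hypersurface $\hat\Psi(U_0)$ is star-shaped and lies between $aU_1$ and $bU_1$.

The contactomorphism induced by $\hat\Psi$ on the manifold of rays is contact isotopic to the identity, by the theorem of Giroux and Massot. So $\hat\Psi$ is the time-one map of a time-dependent Hamiltonian which is homogeneous of degree one. During this isotopy $U_0$ sweeps out a compact set disjoint from the zero section. Cut off the Hamiltonian outside a neighbourhood of this set. The resulting diffeomorphism $\varphi$ takes $U_0$ to $\hat\Psi(U_0)$, and hence takes $D_0$ to the compact region which that hypersurface bounds.
\end{prf}

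\subsection{The obstruction}
The constants in Theorem \ref{embed} are optimal. This is familiar from filtered symplectic homology (see \cite{SZ} for Riemannian metrics), but we give a direct argument. It uses Sikorav's theorem \cite{Sik} that a Hamiltonian image of the zero section in the cotangent bundle of a closed manifold has a generating function quadratic at infinity. The restriction of such a function over a closed submanifold has a critical point, so the image meets the conormal bundle of every closed submanifold.

\begin{prp}\label{obstruct}
Let $D_0,D_1$ be as above and let $\varphi$ be a compactly supported Hamiltonian diffeomorphism. If $\varphi(D_0)\subset bD_1$ then $\ell_0\le b\,\ell_1$, and if $aD_1\subset\varphi(D_0)$ then $a\,\ell_1\le\ell_0$.
\end{prp}
\begin{prf}
The second statement is the first applied to $\varphi^{-1}$, and by scaling we may take $b=1$. Suppose that $\ell_1(\gamma)<L<\ell_0(\gamma)$ for some $\gamma$. Let $d_0$ be the distance function of the first metric on the universal covering $\tilde\Sigma$, choose a base point $o$, and put
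$$\beta(x)=\inf_{k\in\Z}\big(d_0(\gamma^ko,x)+kL\big).$$
This is finite because $d_0(\gamma^{-k}o,o)\ge k\ell_0(\gamma)$ for $k>0$. It satisfies $\beta(\gamma x)=\beta(x)+L$ and $\beta(y)-\beta(x)\le d_0(x,y)$. So $d\beta$ descends to the cylinder $\tilde\Sigma/\langle\gamma\rangle$ and takes values in $D_0$ almost everywhere. The fibres of $D_0$ are convex, so after scaling down slightly and smoothing we obtain a smooth closed one-form $\sigma$ on the cylinder, with values in $D_0$ and period $L'>\ell_1(\gamma)$.

Let $c$ be the closed geodesic of the second metric on the cylinder in the class $\gamma$, parametrized by arc length. It is embedded, for otherwise it would split into two shorter loops, one of which represents a positive power of $\gamma$.

A Hamiltonian isotopy from the identity to $\varphi$ lifts to the cotangent bundle of the cylinder and moves base points by a bounded distance. Take a compact annulus whose interior contains the projections of all trajectories ending over $c$. Embed a neighbourhood of it essentially in a torus, cut off the Hamiltonian outside the annulus, and extend $\sigma$ from the annulus to a closed form on the torus. The image $\Lambda$ of the graph of $\sigma$ under the new isotopy is unchanged over $c$, so there it lies in $D_1$.

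Choose a closed form $\sigma'$ on the torus, cohomologous to $\sigma$, such that $\sigma'(\dot c)$ is the constant $L'/\ell_1(\gamma)$. The translate $\Lambda-\sigma'$ is a Hamiltonian image of the zero section, so it meets the conormal bundle of $c$. This gives a covector in $D_1$ whose value on the unit vector $\dot c$ is $L'/\ell_1(\gamma)>1$, a contradiction.
\end{prf}

Together these results say that $D_0$ can be moved into the interior of $D_1$ if and only if $\sup\ell_0/\ell_1<1$. They also compute the Hamiltonian version of the Banach--Mazur distance:
$$\inf\{\log b:\ b^{-1}D_1\subset\varphi(D_0)\subset bD_1\ \mbox{for some}\ \varphi\}=\sup_\gamma\left\vert\log\frac{\ell_0(\gamma)}{\ell_1(\gamma)}\right\vert.$$

\begin{rmks}

\noindent 1. The inequalities in Theorem \ref{embed} are strict and $\hat\Psi$ is homogeneous, so both results extend to uniform limits of Anosov metrics. These include all Riemannian metrics of nonpositive curvature on $\Sigma$: if $g$ is hyperbolic and $e^{2w}g$ has curvature $K\le0$, then for $0\le t<1$ the metric $e^{2tw}g$ has curvature $e^{-2tw}(te^{2w}K-(1-t))<0$.

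\noindent 2. The symplectic volume of $D$ is $\pi$ times the Holmes--Thompson area, so for Anosov metrics $\ell_0\le\ell_1$ implies the same inequality of areas. The theorem of Cossarini and Sabourau \cite{CS} gives this conclusion for reversible metrics when only the first is Anosov. We do not know whether there is an embedding in that generality.
\end{rmks}

\begin{thebibliography}{99}
\bibitem{As} M.~Asaoka, On invariant volumes of codimension-one Anosov flows and the Verjovsky conjecture, {\it Invent. Math.} {\bf 174} (2008) 435--462.
\bibitem{BM} T.~Barthelm\'e and K.~Mann, Orbit equivalences of $\R$-covered Anosov flows and hyperbolic-like actions on the line (appendix with J.~Bowden), {\it Geom. Topol.} {\bf 28} (2024) 867--899.
\bibitem{BoM} J.~Bowden and T.~Massoni, Topological invariance of Liouville structures for taut foliations, preprint (2025).
\bibitem{Ce} J.~Cerf, Groupes d'automorphismes et groupes de diff\'eomorphismes des vari\'et\'es compactes de dimension 3, {\it Bull. Soc. Math. France} {\bf 87} (1959) 319--329.
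\bibitem{CS} M.~Cossarini and S.~Sabourau, Marked length spectrum and area of surfaces with Anosov geodesic flow, arXiv:2610.32489.
\bibitem{CD} C.~Croke and N.~Dairbekov, Lengths and volumes in Riemannian manifolds, {\it Duke Math. J.} {\bf 125} (2004) 1--14.
\bibitem{EK} R.~Edwards and R.~Kirby, Deformations of spaces of imbeddings, {\it Ann. of Math.} {\bf 93} (1971) 63--88.
\bibitem{FG} F.~T.~Farrell and A.~Gogolev, The space of Anosov diffeomorphisms, {\it J. London Math. Soc.} {\bf 89} (2014) 383--396.
\bibitem{FH} T.~Fisher and B.~Hasselblatt, {\it Hyperbolic flows}, European Mathematical Society (2019).
\bibitem{Fo} P.~Foulon, Estimation de l'entropie des syst\`emes lagrangiens sans points conjugu\'es, {\it Ann. Inst. H. Poincar\'e Phys. Th\'eor.} {\bf 57} (1992) 117--146.
\bibitem{Gh} \'E.~Ghys, Flots d'Anosov sur les 3-vari\'et\'es fibr\'ees en cercles, {\it Ergodic Theory Dynam. Systems} {\bf 4} (1984) 67--80.
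\bibitem{GM} E.~Giroux and P.~Massot, On the contact mapping class group of Legendrian circle bundles, {\it Compos. Math.} {\bf 153} (2017) 294--312.
\bibitem{GR} A.~Gogolev and J.~Marshall Reber, A counterexample to marked length spectrum semi-rigidity, preprint (2023).
\bibitem{Gr} M.~Gromov, Three remarks on geodesic dynamics and fundamental group, {\it Enseign. Math.} {\bf 46} (2000) 391--402.
\bibitem{GKL} C.~Guillarmou, G.~Knieper and T.~Lefeuvre, Geodesic stretch, pressure metric and marked length spectrum rigidity, {\it Ergodic Theory Dynam. Systems} {\bf 42} (2022) 974--1022.
\bibitem{Has} B.~Hasselblatt, Regularity of the Anosov splitting and of horospheric foliations, {\it Ergodic Theory Dynam. Systems} {\bf 14} (1994) 645--666.
\bibitem{Hat} A.~Hatcher, A proof of the Smale conjecture, ${\rm Diff}(S^3)\simeq O(4)$, {\it Ann. of Math.} {\bf 117} (1983) 553--607.
\bibitem{Hit} N.~Hitchin, A Teichm\"uller space for negatively curved surfaces, arXiv preprint (2020).
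\bibitem{Mar} T.~Marty, Skewed Anosov flows in dimension 3 are Reeb-like, {\it J. Eur. Math. Soc.} (2025).
\bibitem{Min} G.~Minty, Monotone (nonlinear) operators in Hilbert space, {\it Duke Math. J.} {\bf 29} (1962) 341--346.
\bibitem{Pot} R.~Potrie, Anosov flows in dimension 3: an outside look, {\it J. Fixed Point Theory Appl.} {\bf 27} (2025).
\bibitem{Sik} J.-C.~Sikorav, Probl\`emes d'intersections et de points fixes en g\'eom\'etrie hamiltonienne, {\it Comment. Math. Helv.} {\bf 62} (1987) 62--73.
\bibitem{SZ} V.~Stojisavljevi\'c and J.~Zhang, Persistence modules, symplectic Banach--Mazur distance and Riemannian metrics, {\it Internat. J. Math.} {\bf 32} (2021).
\bibitem{Th} W.~Thurston, Minimal stretch maps between hyperbolic surfaces, arXiv:math/9801039.
\bibitem{Wo} M.~Wojtkowski, Magnetic flows and Gaussian thermostats on manifolds of negative curvature, {\it Fund. Math.} {\bf 163} (2000) 177--191.
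\end{thebibliography}

\end{document}
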